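\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Transverse Instability of Periodic Water Waves on Shear Currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\def\eps{\varepsilon}
\def\ld{\lambda}
\def\p{\partial}
\def\na{\nabla}
\def\om{\omega}
\def\cB{\mathcal B}
\def\cV{\mathcal V}
\def\cE{\mathcal E}
\def\cZ{\mathcal Z}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fj{\mathfrak j}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
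\def\fs{\mathfrak s}
\def\hz{\hat\zeta}

\begin{document}

\begin{abstract}
According to the classical Craik--Leibovich theory, a periodic water wave on a shear current is unstable to transverse perturbations if the shear points along the wave, and stable to them if the shear is adverse. We prove that for the full Euler equations the wave is unstable in both cases, at every amplitude and every finite depth. We assume only that the vorticity is nonzero at the bed and has no zero of infinite order. The instability occurs for all transverse wave numbers outside a set of finite measure, and for adverse shear it is caused by a mode bound to the bed. We also prove that waves of small amplitude $\eps$ on any nonuniform current have transverse instabilities with growth rate of order $\eps$, in contrast with the rate $\eps^3$ of the irrotational case.
\end{abstract}

\maketitle

\section{Introduction}

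We study periodic traveling gravity waves on an inviscid, incompressible fluid of finite depth, and we allow the flow to have vorticity. Such a wave is two-dimensional and rides on a current that varies with depth. Small waves of this kind go back to Dubreil-Jacotin \cite{DJ}, and Constantin and Strauss \cite{CS} constructed global branches of them for general vorticity. We ask whether they are stable in three dimensions, under disturbances that have the period of the wave and oscillate along its crests.

For irrotational (Stokes) waves, {\it transverse instability} was detected numerically in \cite{MMMSY}. Creedon, Nguyen and Strauss proved it for small amplitude $\eps$, at infinite depth in \cite{CNS1} and at all but finitely many finite depths in \cite{CNS2}. Their growth rate is of order $\eps^3$, and their unstable wave numbers fill an interval of length of order $\eps^3$ near a resonance. Oblique perturbations were treated in \cite{JRSY,BMR} and longitudinal ones in \cite{BM,NS,BMV}. In the presence of vorticity, longitudinal instability was proved by Hur and Lin \cite{HL} for waves on certain unstable currents, and recently by Hsiao, Hur and Yang \cite{HHY} for every constant vorticity in deep water. All of these theorems concern small waves.

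On a shear current there is also a well-known formal theory, due to Craik \cite{Cr1} and Leibovich \cite{Le}. It averages over the waves and treats their Stokes drift as given. It predicts that streamwise rolls, the Langmuir circulations, grow if the shear of the current somewhere has the same sign as the shear of the drift. If the shear is adverse, the rolls merely oscillate. Formal theories in which the rolls act back on small waves were developed in \cite{Gar,Cr2,PW,Ph} and more recently in \cite{VY,Gal}. The main purpose of this paper is to show that, in the exact problem, adverse shear is unstable too, however large the wave.

We now fix the parameters. The wave travels in the positive $x$-direction with period $2\pi$, the transverse variable is $y$, and the bed is $z=-h$. In the frame of the wave the flow has a stream function $\psi$, which increases from $0$ on the bed to $m$ on the surface. The vorticity $\om=-\Delta\psi$ is a smooth function of $\psi\in[0,m]$. With this sign, $\om>0$ is the shear produced by a wind blowing with the wave. The adverse case $\om\le0$ occurs, for instance, in a river flowing against the wave. A {\it steady wave} is a smooth, symmetric, non-flat wave without stagnation (Definition \ref{def:wave}). We call $\ld$ an {\it eigenvalue at wave number $\alpha$} if the linearized Euler equations have a nonzero smooth solution that is $2\pi$-periodic in $x$ and depends on $(t,y)$ through $e^{\ld t+i\alpha y}$.

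\begin{theo}\label{theo:main}
Consider a steady wave of any amplitude and any finite depth. Assume that $\om(0)\ne0$ and that $\om$ has no zero of infinite order. Then there is a positive eigenvalue at every wave number $\alpha>0$ outside a set $\cE$ of finite measure. More precisely:
\begin{itemize}
\item[(i)] If $\om\le0$, there are constants $C>c>0$ such that for every $\alpha\notin\cE$ there is a real eigenvalue $\ld$ with $e^{-C\alpha}\le\ld\le e^{-c\alpha}$.
\item[(ii)] If $\om>0$ somewhere, then at every $\alpha>0$ there is a sequence of positive eigenvalues tending to zero. This part needs no other assumption on $\om$.
\end{itemize}
\end{theo}

\begin{rema}
The hypothesis holds for every nonzero constant vorticity, for every analytic $\om$ with $\om(0)\neq 0$, and for an open dense set of smooth $\om$. Part (i) is the main result. Part (ii) is the Langmuir instability that the formal theory leads one to expect, and we include its short proof in order to cover both signs.
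\end{rema}

The rates in (i) are small because the proof takes $\alpha$ large in order to handle an arbitrary wave. At a fixed wave number and small amplitude we can do much better. Write the streamline $\psi=p$ as $z=H(x,p)$. The local branches in \cite{CS}, along which $\om$ and $m$ are fixed, have the form
\begin{equation}\label{branch}
H(x,p)=H_0(p)+\eps M(p)\cos x+o(\eps)\quad\text{in } C^3,\qquad H_0'>0,\quad M(m)=1 .
\end{equation}

\begin{theo}\label{theo:small}
Consider a family of steady waves of the form \eqref{branch} with a fixed vorticity function $\om\not\equiv0$. For every sufficiently small $\alpha>0$ there is $\mu_*(\alpha)>0$ such that the waves have a real eigenvalue
\[
\ld=\mu_*(\alpha)\,\eps+o(\eps)\qquad\text{as }\eps\to0^+
\]
at wave number $\alpha$. If $\om(0)\ne0$, the same holds for every $\alpha>0$ outside a discrete set.
\end{theo}

\begin{rema}
Thus on any nonuniform current, small waves are unstable in whole intervals of wave numbers that do not shrink with $\eps$. The growth is faster than both the transverse rate $\eps^3$ and the Benjamin--Feir rate $\eps^2$ of Stokes waves.
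\end{rema}

\begin{rema}
Our results are spectral, and we do not address nonlinear instability. At large amplitude we leave open the case in which $\om\le0$ and $\om$ vanishes at the bed or has a zero of infinite order. That case includes irrotational waves.
\end{rema}

Here is the idea behind Theorem \ref{theo:main}(i). We reduce the linearized problem to a bilinear form in one scalar unknown, the displacement $\zeta$ of the particles across the streamlines. This is a version of the variational equation of Frieman and Rotenberg \cite{FR}. We split $\zeta$ into its mean $F(p)$ on each streamline and an oscillating part $X$. For adverse shear, $F$ is held back by an energy $\int|\om|\beta F^2\,dp$, where $\beta(p)$ is a finite-amplitude substitute for the shear of the Stokes drift. An exact identity shows that $\beta$ is positive and vanishes {\it linearly} at the bed.

On the other hand, $F$ cannot move without forcing an oscillation $X$ proportional to $G=\int_0^p\om F$, and the energy of $X$ enters with the destabilizing sign. Near the bed the restoring energy is comparable to $\int p\,(G')^2dp$, which is the Dirichlet integral of a radial function in the plane. In the plane every attractive potential has a bound state, however weak the potential is \cite{Si}. The unstable mode is this bound state. For large $\alpha$ it is concentrated near the bed, and we show that for most $\alpha$ the rest of the fluid and the free surface cannot destroy it.

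Section 2 contains the identity for $\beta$ and the reduction to a bilinear form. In Section 3 we analyze the layer next to the bed. In Section 4 we estimate the outer region and construct the set $\cE$. Theorem \ref{theo:main} is proved in Section 5 and Theorem \ref{theo:small} in Section 6.

\section{Transverse perturbations of waves with vorticity}

\subsection{Steady waves}
In the frame of the wave, the velocity $u$, the pressure $\mathcal P$ and the surface $\eta$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\p_tu+u\cdot\na u+\na\mathcal P=-ge_3,\quad \dv u=0&\text{for }-h<z<\eta,\\
\p_t\eta+u_1\p_x\eta+u_2\p_y\eta=u_3,\quad \mathcal P=0&\text{on }z=\eta,\\
u_3=0&\text{on }z=-h.
\end{cases}
\end{equation}

\begin{defi}\label{def:wave}
A steady wave is a stationary solution $u=(U_1,0,U_3)$, $\mathcal P=P$, $\eta=\eta^*$ of \eqref{euler} that is independent of $y$, $2\pi$-periodic in $x$ and $C^\infty$ up to the boundary. We require that $\eta^*$ is not constant, that $U_1<0$ up to the boundary, and that $\eta^*,U_1$ are even and $U_3$ is odd in $x$.
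\end{defi}

From now on $\na=(\p_x,\p_z)$ and $U=(U_1,U_3)=(-\psi_z,\psi_x)$. Let $\Omega$ be one period of the fluid domain, with its sides identified. Let $\Gamma_p$ be the streamline $\{\psi=p\}$, so that the bed is $\Gamma_0$ and the surface is $S=\Gamma_m$. We set
\[
q=|U|,\qquad W=q^{-2},\qquad D=U\cdot\na,\qquad N=W\na\psi,\qquad \Pi=P+gz .
\]
Then $DU=-\na\Pi$, and Bernoulli's law reads $\frac12q^2+\Pi=I(\psi)$ with $I'=-\om$.

Since $N\cdot\na\psi=1$, the integral curve of $N$ that starts at the point $(\theta,-h)$ meets $\Gamma_p$ at time $p$. This defines orthogonal coordinates $(\theta,p)\in\mathbb T\times[0,m]$ on $\overline\Omega$. If $j>0$ is their Jacobian and $\chi=\dv N=j_p/j$, then
\begin{equation}\label{coord}
dx\,dz=j\,d\theta\,dp,\qquad N\cdot\na=\p_p,\qquad D=-j^{-1}\p_\theta,\qquad D\p_p-\p_pD=\chi D .
\end{equation}
Integrals $\int_\Omega$ are taken with respect to $dx\,dz$, and integrals $\oint$ over a streamline are taken with respect to the travel time $j\,d\theta$. Thus $D$ is skew-symmetric for both.

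We have $\chi=-\om W+q^2W_p$, and Bernoulli's law gives $W_p=2W^2(\om+\Pi_p)$. Hence
\begin{equation}\label{def:b}
b:=\om W-\chi=-2W\Pi_p=2\kappa/q,
\end{equation}
where $\kappa=H_{xx}(1+H_x^2)^{-3/2}$ is the curvature of the streamlines. We define
\[
\beta(p)=-\oint_{\Gamma_p}b,\qquad a=-P_p|_S,\qquad \bar a=\oint_Sa .
\]

\begin{lemm}\label{lemm:beta}
For every steady wave there are $c,C>0$ such that $|b|\le Cp$ and $cp\le\beta(p)\le Cp$. Moreover, $W$ is not constant on the bed, and $\bar a>0$.
\end{lemm}

\begin{proof}
Let $\Theta=\arctan(U_3/U_1)$. From $\dv U=0$ and $DU=-\na\Pi$ we get $\Theta_z=W\Pi_x$ and $\Theta_x=-W\Pi_z$. (The resulting elliptic equation for $\Theta$ is used in \cite{HN}.) Therefore
\begin{equation}\label{eq:Pi}
\dv(W\na\Pi)=0\ \text{ in }\Omega,\qquad \Pi_z=0\ \text{ on }\Gamma_0 .
\end{equation}
In particular $b=0$ on the bed, which gives the upper bounds.

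If $\Pi$ were constant on the bed, then uniqueness in the Cauchy problem for \eqref{eq:Pi} would make it constant in $\Omega$. Then $\Theta\equiv0$ and the surface would be flat. So $\Pi$ is not constant on the bed, and by Bernoulli's law neither is $W$.

On $\Gamma_p$ we have $I(p)-\Pi=\frac12q^2>0$. By the maximum principle for \eqref{eq:Pi}, $I(p)-\Pi>0$ throughout $\{\psi\le p\}$. We apply the divergence theorem in this region to $V=W\na\Pi/(I(p)-\Pi)$. Since $V\cdot\na\psi=2W\Pi_p=-b$ on $\Gamma_p$, we obtain
\[
\beta(p)=\int_{\{\psi<p\}}\frac{W|\na\Pi|^2}{(I(p)-\Pi)^2}.
\]
This is at least $cp$, because $\na\Pi\not\equiv0$ on the bed. Finally, $a=gW\psi_z-\Pi_p$, where $\psi_z>0$ and $\oint_S\Pi_p=0$ by \eqref{eq:Pi}. Hence $\bar a>0$.
\end{proof}

\subsection{Linearization}
We perturb the velocity by $e^{\ld t}(v_1\cos\alpha y,\,v_2\sin\alpha y,\,v_3\cos\alpha y)$, the pressure by $e^{\ld t}\varpi\cos\alpha y$, and the surface by $e^{\ld t}\eta_1\cos\alpha y$. With $v=(v_1,v_3)$ and $s=\ld+D$, the linearization of \eqref{euler} is
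\begin{equation}\label{lin}
\begin{cases}
sv+(v\cdot\na)U+\na\varpi=0,\quad sv_2=\alpha\varpi,\quad \dv v+\alpha v_2=0&\text{in }\Omega,\\
s(\psi_z\eta_1)=v\cdot\na\psi,\quad \varpi=a\psi_z\eta_1&\text{on }S,\\
v\cdot\na\psi=0&\text{on }\Gamma_0 .
\end{cases}
\end{equation}
Write $v=WeU+rN$, so that $e=v\cdot U$ and $r=v\cdot\na\psi$. For any vector $w$,
\[
w\cdot(v\cdot\na)U-v\cdot(w\cdot\na)U=\om(v_3w_1-v_1w_3).
\]
Also $DN-(N\cdot\na)U=\chi U$ by \eqref{coord}. Taking $w=U$ and $w=N$, we find that the first equation in \eqref{lin} is equivalent to
\begin{equation}\label{comp}
se-\om r+D\varpi=0,\qquad s(Wr)+be+\varpi_p=0 .
\end{equation}
We will use the two operators
\[
E=\p_p+\chi,\qquad K=\p_p+\om W=E+b .
\]
Note that $\dv v=D(We)+Er$ and $ED=D\p_p$.

\subsection{The reformulated instability problem}
All functions below are real. We denote the norms of $L^2$ and $H^1$ by $\|\cdot\|$ and $\|\cdot\|_1$, and the mean of $f$ with respect to $d\theta$ by $\bar f(p)$. On each streamline, let $\Lambda$ be the inverse of the positive operator $\phi\mapsto\alpha^2\phi-D(WD\phi)$. We set
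\[
(f,\hat f)_\alpha=\int_\Omega \hat f\,\Lambda f,\qquad
|f|_\alpha=(f,f)_\alpha^{1/2}=\sup_\phi\frac{\int_\Omega f\phi}{\big(\int_\Omega\alpha^2\phi^2+W(D\phi)^2\big)^{1/2}} .
\]
For $\alpha\ge1$, the last formula gives
\begin{equation}\label{alpha}
|f|_\alpha\le C\alpha^{-1}\|f\|,\qquad |Df|_\alpha\le C\|f\|,\qquad \|f-\bar f\|\le C\alpha|Df|_\alpha .
\end{equation}
For the third inequality, take $\phi$ to be the $\theta$-primitive of $f-\bar f$ with mean zero. For fixed $\alpha<1$ the same inequalities hold with constants that depend on $\alpha$. If $F$ depends only on $p$, then $\Lambda F=\alpha^{-2}F$, and so $(F,Df)_\alpha=0$.

On the space $\cV=\{\zeta\in H^1(\Omega):\zeta=0\text{ on }\Gamma_0\}$ we define the bounded bilinear form
\begin{equation}\label{def:B}
\begin{aligned}
\cB_\ld(\zeta,\hz)={}&\int_\Omega W(D\zeta+\ld\zeta)(D\hz-\ld\hz)+\big(DK\zeta+\ld E\zeta,\ DK\hz-\ld E\hz\big)_\alpha\\
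&-\int_\Omega\om b\,\zeta\hz-\oint_Sa\,\zeta\hz .
\end{aligned}
\end{equation}

\begin{prop}\label{prop:reduce}
Let $\ld>0$. If $\cB_\ld(\zeta,\cdot)=0$ for some $\zeta\in\cV\setminus\{0\}$, then $\ld$ is an eigenvalue at wave number $\alpha$.
\end{prop}

\begin{proof}
Let $\phi=\Lambda(DK\zeta+\ld E\zeta)$, so that $\phi,D\phi\in L^2$ and
\begin{equation}\label{eq:phi}
\alpha^2\phi=D(WD\phi+K\zeta)+\ld E\zeta .
\end{equation}
Since $K=E+b$ and the formal adjoint of $E$ is $-\p_p$, the hypothesis is the weak form of
\begin{equation}\label{eq:zeta}
s(Ws\zeta)+b(\om\zeta+D\phi)-\p_p(s\phi)=0\ \text{ in }\Omega,\qquad s\phi+a\zeta=0\ \text{ on }S .
\end{equation}

We first show that $\zeta$ and $\phi$ are smooth. The orbits of $U$ are periodic, with a period that depends smoothly on $p$, so the derivatives of the flow of $U$ grow at most polynomially in time. Hence $s^{-1}=\int_0^\infty e^{-\ld t}e^{-tD}dt$ is bounded on every Sobolev space of $\Omega$, and on $S$ it gains one derivative. Define
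\[
\sigma=s^{-1}(WD\phi+b\zeta)=W\phi+s^{-1}\big(b\zeta-(sW)\phi\big).
\]
Using \eqref{coord} and \eqref{def:b}, we rewrite \eqref{eq:zeta} and \eqref{eq:phi} as
\[
\phi_p-WD\zeta=\ld W\zeta+\om\sigma,\qquad \zeta_p+WD\phi=\alpha^2s^{-1}\phi+\ld\sigma-\om W\zeta .
\]
The first equation shows that $\phi\in H^1$. The left sides form an elliptic system of Cauchy--Riemann type, with boundary conditions $\zeta=0$ on $\Gamma_0$ and $\phi=-s^{-1}(a\zeta)$ on $S$. If $\zeta,\phi\in H^k$, then the right sides are in $H^k$ and the boundary data are in $H^{k+1/2}$. Elliptic regularity gives $\zeta,\phi\in H^{k+1}$, and so both functions are smooth.

Now set
\[
r=s\zeta,\quad e=\om\zeta+D\phi,\quad v_2=-\alpha\phi,\quad\varpi=-s\phi,\quad\eta_1=(\zeta/\psi_z)|_S .
\]
The first equation in \eqref{comp} and the equation $sv_2=\alpha\varpi$ hold identically. The second equation in \eqref{comp} and the boundary conditions follow from \eqref{eq:zeta}, and the divergence condition is \eqref{eq:phi}. Thus \eqref{lin} holds. The solution is nonzero because $r\not\equiv0$.
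\end{proof}

We always write $\zeta=F+X$, where $F=\bar\zeta$. Let $\cV_0$ be the subspace of $\cV$ on which $F=0$. We use the same symbol for a quadratic form and for its polarization. Define
\[
\fa(\zeta)=\int_\Omega W(DX)^2+|DK\zeta|_\alpha^2 .
\]
Since $DK\zeta=DX_p+D(\om W\zeta)$, the inequalities \eqref{alpha} imply
\begin{equation}\label{X}
\|X\|\le C\fa(\zeta)^{1/2},\qquad\|X\|_1\le C\alpha\,\fa(\zeta)^{1/2}+C\|\om F\|,\qquad \fa(F)\le C\alpha^{-2}\|\om F\|^2 .
\end{equation}
These estimates are obtained streamline by streamline, so they remain valid when all the integrals are restricted to an interval of $p$.

\section{The layer next to the bed}

In Sections 3 and 4 we assume that $\om\le0$, that $\om(0)<0$, and that $\om$ has no zero of infinite order. The wave number $\alpha$ is large, and $\tau=\ld/\alpha\in(0,1/2)$. Constants do not depend on $\alpha$ or $\tau$.

\subsection{The restoring energy and the forced oscillation}
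Define
\[
\fn(F)=\int_0^m|\om|\beta F^2dp+\bar aF(m)^2+\tau^2\int_\Omega F_p^2,\qquad
\cZ(F)=\min_{X\in\cV_0}\fa(F+X).
\]
The minimum exists by \eqref{X}. We also need the linear functional
\[
\ell(F)=\int_0^{1/\alpha}e^{\alpha p-1}\om F\,dp .
\]

\begin{lemm}\label{lemm:Z}
There are constants $C_0,C,c>0$ such that:
\begin{itemize}
\item[(a)] $\cZ(F)\le C_0\alpha^{-1}\big(\fn(F)+\ell(F)^2\big)$;
\item[(b)] $\ell(F)^2\le C\log(1/\tau)\,\fn(F)$;
\item[(c)] if $F\ge0$ is supported in $[0,1/(2\alpha)]$, then $\cZ(F)\ge c\alpha^{-1}\big(\int F\,dp\big)^2$.
\end{itemize}
\end{lemm}

\begin{proof}
(a) Let $G(p)$ solve $G'+\alpha G=\om F$ with $G(0)=0$, so that $G(1/\alpha)=\ell(F)$. Put $\widetilde W=W-\overline W$ and $X=-\widetilde WG$. Then
\[
DK(F+X)=G\,D\big(\alpha W-\widetilde W_p-\om W\widetilde W\big),
\]
and \eqref{alpha} gives $\cZ(F)\le C\|G\|^2$. By Lemma \ref{lemm:beta}, $\int p\,\om^2F^2dp\le C\fn(F)$. For $p<1/\alpha$ we integrate backward from $1/\alpha$ and use the Cauchy--Schwarz inequality to get
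\[
G(p)^2\le C\ell(F)^2+C\log\Big(\frac1{\alpha p}\Big)\,\fn(F).
\]
For $p>1/\alpha$, Young's convolution inequality gives
\[
\int_{1/\alpha}^mG^2dp\le C\alpha^{-1}\ell(F)^2+C\alpha^{-2}\int_{1/\alpha}^m\om^2F^2dp\le C\alpha^{-1}\big(\ell(F)^2+\fn(F)\big).
\]
These two bounds prove (a).

(b) Let $\rho=\tau^{2/3}$. Since $F(0)=0$, we have $\int_0^\rho|F|\,dp\le\rho^{3/2}\|F_p\|=\tau\|F_p\|$. On $(\rho,m)$ the Cauchy--Schwarz inequality gives $\big(\int|\om F|\,dp\big)^2\le C\log(1/\tau)\fn(F)$.

(c) By Lemma \ref{lemm:beta}, $w(\theta)=\widetilde W(\theta,0)$ is not identically zero. Let $w_1$ be a periodic primitive of $w$, and let $k(p)=(1-\alpha p)_+$. Testing $DK\zeta$ against $k(p)w_1(\theta)$, we find
\[
\Big|\iint kw\,K\zeta\,d\theta\,dp\Big|\le C\alpha^{1/2}|DK\zeta|_\alpha .
\]
Now $K\zeta=F_p+(X_p+\om WX)+\om WF$. The first term contributes zero to the integral. After an integration by parts in $p$, the second contributes at most $C\alpha^{1/2}\|X\|$. The third contributes at least $c\int F\,dp$ in absolute value, because $\om(0)\ne0$ and $\int wW\,d\theta\to\int w^2d\theta>0$ as $p\to0$. Thus $\big(\int F\,dp\big)^2\le C\alpha\,\fa(F+X)$ for every $X\in\cV_0$.
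\end{proof}

We set $L(\zeta)=L(F)=(4C_0/\alpha)^{1/2}\ell(F)$. For large $\alpha$, part (a) becomes
\begin{equation}\label{quarter}
\cZ\le\tfrac14(\fn+L^2).
\end{equation}
From now on we equip $\cV$ with the Hilbert norm
\[
\|\zeta\|_*^2=\fa(\zeta)+\fn(F)+L(F)^2 ,
\]
which for fixed $\alpha$ and $\tau$ is equivalent to the $H^1$ norm. Norms of functionals, of forms and of their inverses refer to $\|\cdot\|_*$.

\subsection{A symmetric approximation}
For $p_1>0$ to be chosen, we split the symmetric form $\fb(\zeta)=\cB_0(\zeta,\zeta)-\tau^2\int_\Omega F_p^2$ as
\begin{equation}\label{split}
\fb=\fa-\fn-\fp-\fq,
\end{equation}
where
\[
\fp(\zeta)=\int_{\{p<p_1\}}\om b(\zeta^2-F^2),\qquad
\fq(\zeta)=\int_{\{p>p_1\}}\om b(\zeta^2-F^2)+\oint_Sa(\zeta^2-F^2).
\]
We use Lemma \ref{lemm:beta}, the estimates \eqref{X}, and the trace inequality $\oint_SX^2\le C\|X\|\|X\|_1$ on $\{p>p_1\}$. They give
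\begin{equation}\label{pq}
\|\fp\|\le Cp_1^{1/2},\qquad\|\fq\|\le C(p_1)\,\alpha ,
\end{equation}
where the first constant does not depend on $p_1$.

\begin{lemm}\label{lemm:error}
There is $\nu>0$ such that $\|\cB_\ld-\fb\|\le C\alpha^2\tau^\nu$ whenever $\alpha^2\tau^\nu\le1$.
\end{lemm}

\begin{proof}
The function $p\,\om(p)$ has finitely many zeros in $[0,m]$. Let $n\ge1$ be their largest order. At a distance at least $d$ from these zeros we have $|\om|\beta\ge cd^n$. Using the Poincar\'e inequality in the $2d$-neighborhood of each zero, we obtain
\[
\|F\|^2\le C(d^{-n}+d^2\tau^{-2})\,\fn(F)
\]
for small $d$. The choice $d=\tau^\nu$, with $\nu=2/(n+2)$, gives $\tau\|F\|\le C\tau^\nu\fn(F)^{1/2}$. By \eqref{X},
\begin{equation}\label{small}
\ld\big(\|X\|_1+\|F\|\big)\le C\alpha^2\tau^\nu\|\zeta\|_* .
\end{equation}
In \eqref{def:B} write $E\zeta=F_p+(X_p+\chi\zeta)$. Delete $\ld\zeta$ from the first term and $\ld(X_p+\chi\zeta)$ from the second, and do the same for $\hz$. What remains is exactly $\fb$, because $(F_p,Df)_\alpha=0$ and $\ld^2|F_p|_\alpha^2=\tau^2\int_\Omega F_p^2$. The deleted terms are controlled by \eqref{small}.
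\end{proof}

\subsection{The bound state}
The layer next to the bed is described by the form
\[
\fc=\fa-\fn-\fp-L^2,\qquad\text{so that}\qquad \fb-L^2=\fc-\fq .
\]

\begin{prop}\label{prop:layer}
There are constants $p_1,c_3>0$ and $c_2>c_1>0$ such that the following holds for all large $\alpha$. The form $\fc$ is invertible, with $\|\fc^{-1}\|\le2$. The solution $u_\tau\in\cV$ of $\fc(u_\tau,\cdot)=-L$ satisfies
\[
L(u_\tau)\le1-c_3\quad\text{for }\tau=\tau_1:=e^{-c_1\alpha},\qquad
L(u_\tau)\ge1+c_3\quad\text{for }\tau=\tau_2:=e^{-c_2\alpha}.
\]
\end{prop}

\begin{proof}
We first omit $\fp$ and consider $\fc_0=\fa-\fn-L^2$. Let $F^\sharp\in F+\cV_0$ be the minimizer in the definition of $\cZ(F)$. Every $\zeta\in\cV$ can be written uniquely as $X_0+F^\sharp$ with $X_0\in\cV_0$, and
\[
\|\zeta\|_*^2=\fa(X_0)+(\fn+L^2+\cZ)(F),\qquad \fc_0(\zeta)=\fa(X_0)-(\fn+L^2-\cZ)(F).
\]
By \eqref{quarter}, $\fc_0$ is invertible and $\|\fc_0^{-1}\|\le5/3$. The solution $u^0$ of $\fc_0(u^0,\cdot)=-L$ has $X_0=0$, and
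\begin{equation}\label{max}
L(u^0)=\max_F\big\{2L(F)-L(F)^2-\fn(F)+\cZ(F)\big\}.
\end{equation}

Let $\tau=\tau_1$. If $c_1$ is small, Lemma \ref{lemm:Z}(b) gives $L^2\le\frac12\fn$. Then $\cZ\le\frac38\fn$ by \eqref{quarter}, so the expression in braces is at most $2L-\frac94L^2\le\frac49$.

Next let $\tau=\tau_2$ and $\rho=\tau^{2/3}$, and consider
\begin{equation}\label{log}
F(p)=(1-2\alpha p)_+\,\frac p{p^2+\rho^2}.
\end{equation}
For large $\alpha$, the integrals $\int F\,dp$ and $\int pF^2dp$ are both comparable to $\log(1/\rho)=\frac23c_2\alpha$, while $\tau^2\int F_p^2\,dp\le C$. Also $|\ell(F)|$ is comparable to $\int F\,dp$. Therefore $\fn(F)\le Cc_2^{-1}L(F)^2$, and Lemma \ref{lemm:Z}(c) gives $\cZ(F)\ge3c_3L(F)^2$. Here $C$ and $c_3$ are independent of $c_2$, and we may assume $c_3\le\frac14$. We choose $c_2>c_1$ so large that $Cc_2^{-1}\le c_3$. Inserting $F/L(F)$ in \eqref{max}, we get $L(u^0)\ge1+2c_3$.

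None of these constants depends on $p_1$, and $\|L\|\le1$. By \eqref{pq} we can therefore fix $p_1$ so small that $\|\fc^{-1}\|\le2$ and $|L(u_\tau)-L(u^0)|\le c_3$. We also require that $\om<0$ on $[0,p_1]$.
\end{proof}

From now on $p_1$ is fixed, $p_0=p_1/4$, $\alpha>1/p_0$ and $0<\tau\le\tau_1$. Constants may depend on $p_1$. Multiplication by a function $k(p)$ preserves the splitting $\zeta=F+X$, and
\begin{equation}\label{commute}
DK(k\zeta)=kDK\zeta+k'DX .
\end{equation}
Suppose that $|k|\le1$, that $|k'|\le C\alpha$, and that $k'$ is supported in $[p_0,p_1]$. Then \eqref{alpha} and \eqref{commute} show that $\|k\zeta\|_*\le C\|\zeta\|_*$.

The next lemma uses the weight method of Combes and Thomas \cite{CT}. For a small $\gamma>0$ let
\[
\varphi(p)=\gamma\alpha\min\{(p-2p_0)_+,\,2p_0\}.
\]
Thus $\varphi=0$ on $[0,2p_0]$ and $\varphi=c_4\alpha$ on $[p_1,m]$, where $c_4=2\gamma p_0$.

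\begin{lemm}\label{lemm:weight}
One can fix $\gamma>0$ so that, for all large $\alpha$ and all $\zeta\in\cV$,
\[
\|e^{\pm\varphi}\zeta\|_*\le3\sup_{\|\hz\|_*\le1}\fc(\zeta,e^{\pm\varphi}\hz).
\]
\end{lemm}

\begin{proof}
We compare $\fc(e^{\mp\varphi}\zeta,e^{\pm\varphi}\hz)$ with $\fc(\zeta,\hz)$. The term $L^2$ and the terms without $p$-derivatives are unchanged. In $\fa$, the function $DK\zeta$ is modified by $\mp\varphi'DX$, and $|\varphi'DX|_\alpha\le C\gamma\|\zeta\|_*$. In $\fn$, the function $\tau F_p$ is modified by $\mp\tau\varphi'F$, whose $L^2$ norm is at most $C\tau\alpha\|\zeta\|_*$. So the two forms differ in norm by $O(\gamma+\tau\alpha)$. When this is at most $1/6$, the conjugated form has an inverse of norm at most $3$.
\end{proof}

\section{The outer region}

Let $\cV^{\rm out}$ consist of the functions in $\cV$ that vanish for $p\le p_0$. Note that $L=0$ on $\cV^{\rm out}$. Since we know nothing quantitative about the wave, $\fb$ may be degenerate on this space at some wave numbers. We show that such wave numbers are rare, uniformly in $\tau$. Below, $n$ denotes an integer that may increase from line to line.

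\subsection{The exceptional set}
In the limit $\tau\to0$, the function $F$ and its surface value $f$ become independent unknowns. For $X\in\cV_0\cap\cV^{\rm out}$, $F\in L^2((p_0,m),|\om|dp)$ and $f\in\mathbb R$, define
\[
\fh(X,F,f)=\int_\Omega W(DX)^2+|D(KX+\om WF)|_\alpha^2-\int_\Omega\om b(F+X)^2-\oint_Sa(f+X)^2 .
\]
By Lemma \ref{lemm:beta} and \eqref{X}, $\fh$ is uniformly negative definite in $(F,f)$ for large $\alpha$. Let $\fg_\alpha(X)=\max_{F,f}\fh(X,F,f)$. At the maximizer we set
\begin{equation}\label{outerphi}
\phi=\Lambda D(KX+\om WF).
\end{equation}
Since $\om\ne0$ almost everywhere, variation with respect to $F$ gives
\begin{equation}\label{F}
\beta(p)F(p)=\oint_{\Gamma_p}(bX-\phi\,DW).
\end{equation}
By \eqref{X} and the trace inequality,
\begin{equation}\label{g}
C\|X\|_1^2\ge\fg_\alpha(X)\ge\fh(X,0,0)\ge\tfrac12\fa(X)-C\alpha^2\|X\|^2\ge c\alpha^{-2}\|X\|_1^2-C\alpha^2\|X\|^2 .
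\end{equation}
Thus $\fg_\alpha$ defines a self-adjoint operator with compact resolvent on the $L^2$ closure of $\cV_0\cap\cV^{\rm out}$. The form is analytic and nonincreasing in $\alpha$. So its ordered eigenvalues $\mu_k(\alpha)$ are continuous, nonincreasing and piecewise analytic \cite[Chapter VII]{Kato}.

\begin{lemm}\label{lemm:E}
For all $\alpha$ outside a set $\cE$ of finite measure, $|\mu_k(\alpha)|\ge\alpha^{-12}$ for every $k$.
\end{lemm}

\begin{proof}
Let $X$ be an eigenfunction with $\|X\|=1$ and eigenvalue $|\mu_k|\le1$. By \eqref{g}, $\|X\|_1\le C\alpha^2$. Since $\p_\alpha\Lambda=-2\alpha\Lambda^2$, first-order perturbation theory gives $\mu_k'=-2\alpha\int_\Omega\phi^2$ wherever the eigenvalue branch is analytic. We need a lower bound for $\phi$.

For fixed $p$, let $|\cdot|_0$ and $|\cdot|_{-1}$ be the norms of $L^2(\mathbb T)$ and $H^{-1}(\mathbb T)$. Equation \eqref{outerphi} says that
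\[
D\big(X_p+\om W(X+F)+WD\phi\big)=\alpha^2\phi .
\]
Because $X_p$ has mean zero, it follows that $|X_p|_{-1}\le C(|X|_{-1}+|F|+\alpha^2|\phi|_0)$. By \eqref{F}, $|F|\le C(|X|_{-1}+|\phi|_0)$. Since $X=0$ at $p=p_0$, Gronwall's inequality yields $\sup_p|X|_{-1}\le C\alpha^2\|\phi\|$. Hence
\[
1=\|X\|^2\le C\sup_p|X|_{-1}\,\|X\|_1\le C\alpha^4\|\phi\| .
\]
Therefore $\mu_k'\le-c\alpha^{-7}$ almost everywhere on $\{|\mu_k|\le1\}$.

Now let $A$ be large. For each $k$, the set of $\alpha\in[A,2A]$ with $|\mu_k(\alpha)|\le A^{-12}$ has measure at most $CA^{-5}$. By \eqref{g} and Weyl's bound in two dimensions, this set is nonempty for at most $CA^4$ values of $k$. So the exceptional part of $[A,2A]$ has measure at most $C/A$. We sum over dyadic $A$.
\end{proof}

We enlarge $\cE$ by a bounded interval, so that every $\alpha\notin\cE$ is as large as we need.

\subsection{The outer estimate}

\begin{prop}\label{prop:outer}
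There is $n$ such that, for $\alpha\notin\cE$, $0<\tau\le\tau_1$ and $\zeta\in\cV^{\rm out}$,
\[
\|\zeta\|_*\le\alpha^nR,\qquad\text{where}\quad R=\sup\big\{\fb(\zeta,\hz):\hz\in\cV^{\rm out},\ \|\hz\|_*\le1\big\}.
\]
\end{prop}

\begin{proof}
{\bf 1.} On $\cV^{\rm out}$ we have $\fa(F)\le\frac12\fn(F)$ by \eqref{X}. Hence $\|X\pm F\|_*^2\le2(\fa(X)+\fn(F))$. Also, by \eqref{g},
\[
\fb(\zeta,X-F)=\fb(X)-\fb(F)\ge\tfrac12\big(\fa(X)+\fn(F)\big)-C\alpha^2\|X\|^2 .
\]
It follows that
\begin{equation}\label{garding}
\|\zeta\|_*\le C(R+\alpha\|X\|).
\end{equation}

{\bf 2.} We estimate $\|X\|$ by duality. Let $X^*$ solve $\fg_\alpha(X^*,\hat X)=\int_\Omega X\hat X$ for all $\hat X\in\cV_0\cap\cV^{\rm out}$. Let $(F^*,f^*)$ be the corresponding maximizer, and define $\phi^*$ by \eqref{outerphi}. Then
\begin{equation}\label{dual}
\fh\big((X^*,F^*,f^*),(\hat X,\hat F,\hat f)\big)=\int_\Omega X\hat X\qquad\text{for all }(\hat X,\hat F,\hat f).
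\end{equation}
By Lemma \ref{lemm:E} and \eqref{g}, the quantities $\|X^*\|_1$, $\|\om F^*\|$, $|f^*|$ and $\|\phi^*\|$ are at most $\alpha^n\|X\|$.

In \eqref{dual} take $\hat X=k(p)\widetilde W$ with $k\in C_c^\infty(p_0,m)$, and $\hat F=\hat f=0$. The only term that contains $k'$ is $\int k'(p)\big(\oint_{\Gamma_p}\phi^*DW\big)dp$. The remaining terms are at most $\alpha^n\|X\|\|k\|$. Thus $p\mapsto\oint_{\Gamma_p}\phi^*DW$ belongs to $H^1(p_0,m)$, and \eqref{F} gives $\|F^*\|_1\le\alpha^n\|X\|$.

{\bf 3.} Add to $F^*$ linear corrections supported within distance $\tau$ of $p_0$ and of $m$. We obtain $F^\tau\in H^1(p_0,m)$ with $F^\tau(p_0)=0$, $F^\tau(m)=f^*$ and
\[
\|F^\tau-F^*\|+\tau\|F^\tau_p\|\le\tau^{1/2}\alpha^n\|X\| .
\]
Then $X^*+F^\tau\in\cV^{\rm out}$, and its norm is at most $\alpha^n\|X\|$. Taking $(\hat X,\hat F,\hat f)=(X,F,F(m))$ in \eqref{dual}, we find
\[
\|X\|^2\le\fb(\zeta,X^*+F^\tau)+\tau^{1/2}\alpha^n\|X\|\|\zeta\|_*\le\alpha^n\big(R+\tau^{1/2}\|\zeta\|_*\big)\|X\| .
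\]
We insert this bound in \eqref{garding}. Since $\tau\le e^{-c_1\alpha}$, the term containing $\|\zeta\|_*$ can be absorbed.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

\subsection{Adverse vorticity}

\begin{lemm}\label{lemm:glue}
For $\alpha\notin\cE$ and $0<\tau\le\tau_1$, the form $\cB_\ld-L^2$ is invertible on $\cV$, and its inverse has norm at most $\alpha^n$.
\end{lemm}

\begin{proof}
By Lemma \ref{lemm:error}, $\cB_\ld-\fb$ is exponentially small in $\alpha$. So it suffices to treat $\fb-L^2$. This form is symmetric, and hence an a priori estimate is enough.

Suppose that $(\fb-L^2)(\zeta,\cdot)=\mathcal F$. Since $\varphi=c_4\alpha$ on the region where $\fq$ is supported,
\[
\fc(\zeta,e^{-\varphi}\hz)=\mathcal F(e^{-\varphi}\hz)+e^{-c_4\alpha}\fq(\zeta,\hz).
\]
Fix a smooth cutoff $k(p)$ that equals $1$ on $[0,p_0]$ and $0$ on $[2p_0,m]$. Then $k\zeta=ke^{-\varphi}\zeta$, so Lemma \ref{lemm:weight} and \eqref{pq} give
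\begin{equation}\label{inner}
\|k\zeta\|_*\le C\|\mathcal F\|+C\alpha e^{-c_4\alpha}\|\zeta\|_* .
\end{equation}
The function $(1-k)\zeta$ belongs to $\cV^{\rm out}$. For $\hz\in\cV^{\rm out}$ we have $\fb((1-k)\zeta,\hz)=\mathcal F(\hz)-\fb(k\zeta,\hz)$. By Proposition \ref{prop:outer},
\[
\|(1-k)\zeta\|_*\le\alpha^n\big(\|\mathcal F\|+\|k\zeta\|_*\big).
\]
Combining this with \eqref{inner} and absorbing the exponentially small term, we get $\|\zeta\|_*\le\alpha^n\|\mathcal F\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(i)]
Fix $\alpha\notin\cE$. For $\tau\in[\tau_2,\tau_1]$ and $\ld=\alpha\tau$, let $\zeta_\tau\in\cV$ be the solution of $(\cB_\ld-L^2)(\zeta_\tau,\cdot)=-L$. It depends continuously on $\tau$, and
\begin{equation}\label{scalar}
\cB_\ld(\zeta_\tau,\cdot)=\big(L(\zeta_\tau)-1\big)L .
\end{equation}
We compare $\zeta_\tau$ with the function $u_\tau$ of Proposition \ref{prop:layer}. Since $L(e^\varphi\hz)=L(\hz)$, Lemma \ref{lemm:weight} gives $\|e^\varphi u_\tau\|_*\le3$. Hence the functional $\fq(u_\tau,\cdot)=e^{-c_4\alpha}\fq(e^\varphi u_\tau,\cdot)$ has norm at most $C\alpha e^{-c_4\alpha}$. Moreover,
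\[
(\cB_\ld-L^2)(\zeta_\tau-u_\tau,\cdot)=\fq(u_\tau,\cdot)-(\cB_\ld-\fb)(u_\tau,\cdot).
\]
By Lemmas \ref{lemm:error} and \ref{lemm:glue}, $\|\zeta_\tau-u_\tau\|_*$ is exponentially small in $\alpha$.

Proposition \ref{prop:layer} now shows that $L(\zeta_{\tau_1})<1<L(\zeta_{\tau_2})$. Therefore $L(\zeta_\tau)=1$ for some $\tau\in(\tau_2,\tau_1)$. For this $\tau$ we have $\zeta_\tau\ne0$, and $\cB_\ld(\zeta_\tau,\cdot)=0$ by \eqref{scalar}. By Proposition \ref{prop:reduce}, $\ld=\alpha\tau$ is an eigenvalue. It lies between $e^{-c_2\alpha}$ and $e^{-c_1\alpha/2}$.
\end{proof}

\subsection{Vorticity that is positive somewhere}
So far we have not used the symmetry of the wave. Let $\check\zeta(\theta,p)=\zeta(-\theta,p)$. This reflection reverses $D$ and commutes with $K$, $E$ and $\Lambda$, while $W$, $b$ and $a$ are even. Hence
\begin{equation}\label{sym}
(\zeta_1,\zeta_2)\mapsto\cB_\ld(\zeta_1,\check\zeta_2)\quad\text{is a symmetric form for every real }\ld .
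\end{equation}

\begin{proof}[Proof of Theorem \ref{theo:main}(ii)]
Fix $\alpha>0$. In this proof the constants depend on $\alpha$, and $\cV$ carries the $H^1$ norm. By Lemma \ref{lemm:beta} there is an open interval $J\subset(0,m)$ on which $\om\beta\ge c>0$.

By compactness, for any $\delta>0$ there is a closed, reflection-invariant subspace $\cV_1\subset\cV_0$ of finite codimension on which $\|X\|+\|X\|_{L^2(S)}\le\delta\|X\|_1$. For $X\in\cV_1$ and $F\in C_c^\infty(J)$,
\[
\cB_0(F+X,F+X)=\fa(F+X)+\int_0^m\om\beta F^2dp-\int_\Omega\om b(2FX+X^2)-\oint_SaX^2 .
\]
By \eqref{X}, we can fix $\delta$ so small that
\begin{equation}\label{positive}
\cB_0(F+X,F+X)\ge c\big(\|X\|_1^2+\|F\|^2\big).
\end{equation}

Let $\cV_2$ be a reflection-invariant complement of $\cV_1$ in $\cV_0$. Let $\mathcal W$ be the space of functions $w=F+X_2\in\cV$ with $X_2\in\cV_2$. For small $\ld\ge0$, the form $\cB_\ld$ is coercive on $\cV_1$. So for each $w\in\mathcal W$ there is a unique $X_\ld(w)\in\cV_1$ such that $\cB_\ld(w+X_\ld(w),\cdot)$ vanishes on $\cV_1$. By \eqref{sym}, the form
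\[
\fs_\ld(w_1,w_2)=-\cB_\ld\big(w_1+X_\ld(w_1),\check w_2\big)
\]
is symmetric on $\mathcal W$. It is norm continuous in $\ld\ge0$, and its kernel corresponds to the kernel of $\cB_\ld$.

The derivative $F_p$ enters \eqref{def:B} only through terms that carry the factor $\ld^2$. Writing $[w]=\|F\|+|F(m)|+\|X_2\|_1$, we therefore have $\|X_\ld(w)\|_1\le C(\ld^2\|F_p\|+[w])$ and
\[
\fs_\ld(w,w)\ge c\ld^2\|F_p\|^2-C\big(\ld^2\|F_p\|+[w]\big)^2 .
\]
Thus for small $\ld>0$ the form $\fs_\ld$ is coercive modulo a compact form. Its Morse index is finite, and is locally constant wherever the kernel is trivial.

By \eqref{positive}, $\fs_0$ is negative definite on the infinite-dimensional space $C_c^\infty(J)$. Hence the Morse index of $\fs_\ld$ tends to infinity as $\ld\to0^+$. So $\fs_\ld$ has a nontrivial kernel along a sequence of positive $\ld$ tending to zero, and Proposition \ref{prop:reduce} completes the proof.
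\end{proof}

\section{Proof of Theorem \ref{theo:small}}

\subsection{The limiting form}
Let $q_0=1/H_0'$, so that $\om=-q_0q_0'$. The steady problem linearized at the current is \cite{CS}
\begin{equation}\label{M}
(q_0^3M')'=q_0M,\qquad M(0)=0,\qquad q_0^3M'(m)=gM(m).
\end{equation}
Since $M(m)=1$, it follows that $M'>0$ on $[0,m]$. As $\eps\to0$ we have $\theta=x+O(\eps)$, $j\to1/q_0$ and $a\to g/q_0$. From $W=H_p^2/(1+H_x^2)$ and \eqref{def:b} we get
\[
W=q_0^{-2}+2\eps q_0^{-1}M'\cos\theta+o(\eps)\ \text{ in }C^1,\qquad b=-2\eps q_0^{-1}M\cos\theta+o(\eps),
\]
\[
\beta=-2\int_0^{2\pi}\frac{(H_p^2-H_0'^2)H_{xx}}{(1+H_x^2)^2}\,dx=4\pi\eps^2q_0^{-1}MM'+o(\eps^2).
\]
Fix $\alpha>0$, put $\ld=\eps\mu$, and now write
\[
\zeta=X+\eps^{-1}F+fp/m,\qquad X\in\cV_0,\quad F\in H_0^1(0,m),\quad f\in\mathbb R .
\]
Substitute these expansions in \eqref{def:B}. In the variables $(X,F,f)$, the form $\cB_{\eps\mu}$ converges in norm, uniformly for bounded $\mu$, to a symmetric form. The limit is the sum of the following terms.
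\begin{itemize}
\item The term $-\bar af^2$.
\item The term $-\mu^2\mathfrak r(F)$, where $\mathfrak r(F)=\int_\Omega WF^2+\alpha^{-2}(EF)^2$ is evaluated at $\eps=0$ and is coercive on $H_0^1$.
\item For each Fourier component $q_0Y(p)\cos k\theta$ or $q_0Y(p)\sin k\theta$ of $X$, other than the $\cos\theta$ component, the term $\pi\fj_k(Y)$, where
\[
\fj_k(Y)=\int_0^m\Big(k^2q_0Y^2+\frac{k^2q_0^3}{k^2+\alpha^2}Y'^2\Big)dp-gY(m)^2 .
\]
\item For the component $q_0Y(p)\cos\theta$, which is the only one coupled to $F$, the term $\pi\fj(Y,F)$, where
\[
\fj(Y,F)=\int_0^m\Big(q_0Y^2+\frac{q_0^3}{1+\alpha^2}\Big(Y'+\frac{2\om M'}{q_0^2}F\Big)^2+\frac{4\om M}{q_0}\big(FY+M'F^2\big)\Big)dp-gY(m)^2 .
\]
\end{itemize}
Note that $\fj(Y,0)=\fj_1(Y)$. Every $\fj_k$ is positive definite on $\{Y(m)=0\}$. By \eqref{M},
\begin{equation}\label{jM}
\fj_1(M,Y)=-\frac{\alpha^2}{1+\alpha^2}\int_0^mq_0^3M'Y'dp ,
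\end{equation}
so $\fj_1(M)<0$. Hence $\fj_1$ is nondegenerate and has exactly one negative direction.

For $k\ge2$, the form $\fj_k$ is strictly decreasing in $\alpha$, so it degenerates for at most one $\alpha$. For bounded $\alpha$ it is positive definite when $k$ is large. At $\alpha=0$ it is positive definite for all $k\ge2$, because $M$ is the ground state of \eqref{M}. Thus all the $\fj_k$ are nondegenerate when $\alpha$ lies outside a discrete set that stays away from $0$. We assume this from now on.

We can then eliminate $X$ and $f$. This leaves the form $\pi\mathfrak S-\mu^2\mathfrak r$ on $H_0^1(0,m)$, where $\mathfrak S(F)$ is the critical value of $\fj(\cdot,F)$. By the signature of $\fj_1$,
\begin{equation}\label{S}
\mathfrak S(F)=\max_{t\in\mathbb R}\ \min_{Y(0)=Y(m)=0}\fj(Y+tM,F).
\end{equation}

\subsection{The unstable eigenvalue}

\begin{lemm}\label{lemm:S}
We have $\mathfrak S(F)>0$ for some $F\in H_0^1(0,m)$, provided that $\om\not\equiv0$ and $\alpha$ is small, or that $\om(0)\ne0$.
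\end{lemm}

\begin{proof}
Suppose that $\om\not\equiv0$, and take $F=p(m-p)\om$. We expand
\[
\fj(Y+tM,F)=\fj(Y,F)+2t\,\fj_1(M,Y)+t^2\fj_1(M)+4t\int_0^m\om F\Big(\frac{q_0M'^2}{1+\alpha^2}+\frac{M^2}{q_0}\Big)dp .
\]
The last integral is positive. By \eqref{jM}, for $\alpha\le1$ and $t>0$ the minimum in \eqref{S} is at least $ct-C-Ct^2\alpha^2$. This is positive if we first choose $t$ large and then $\alpha$ small.

Now suppose that $\om(0)\ne0$, and let $\alpha$ be arbitrary. By normalizing functions of the type \eqref{log}, we obtain $F_n\ge0$ in $H_0^1$ with supports shrinking to $\{0\}$, with $\int F_n\,dp=1$ and with $\int pF_n^2dp\to0$. The functions $G_n(p)=\int_0^p2\om M'q_0^{-2}F_n$ converge in $L^2$ to a nonzero constant. Let $Y(0)=Y(m)=0$ and $Z=Y+G_n$. Since $|M|\le Cp$,
\[
\fj(Y,F_n)\ge c\int_0^m\big((Z-G_n)^2+Z'^2\big)dp-o(1),
\]
uniformly in $Y$. Because $Z(0)=0$, the integral is bounded below by a positive constant for large $n$. So \eqref{S} with $t=0$ gives $\mathfrak S(F_n)>0$.
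\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:small}]
The form $\mathfrak S$ is bounded on $L^2$, so it is compact on $H_0^1$. By Lemma \ref{lemm:S}, we may define $\mu_*>0$ by $\mu_*^2=\max\pi\mathfrak S/\mathfrak r$. Then $\pi\mathfrak S-\mu^2\mathfrak r$ is negative definite for $\mu>\mu_*$, and it has a positive direction for $0<\mu<\mu_*$.

For small $\eps$ we can also eliminate $X$ and $f$ from $\cB_{\eps\mu}$. The reflection preserves the space of pairs $(X,f)$ and fixes $F$. So by \eqref{sym}, the resulting form on $H_0^1$ is symmetric. It is continuous in $\mu$, and it converges in norm to $\pi\mathfrak S-\mu^2\mathfrak r$.

Fix $\delta\in(0,\mu_*)$. For small $\eps$ and $|\mu-\mu_*|\le\delta$, the essential spectrum of this form is negative. The top of its spectrum is positive at $\mu_*-\delta$ and negative at $\mu_*+\delta$. Hence the form has a nontrivial kernel at some $\mu$ in between. By Proposition \ref{prop:reduce}, $\eps\mu$ is an eigenvalue. Since $\delta$ is arbitrary, the theorem follows.
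\end{proof}

\begin{thebibliography}{99}

\bibitem{BMR} M. Berti, A. Maspero and A. M. Radakovic, McLean resonances and $3d$ spectral instability of Stokes waves, arXiv:2607.01939 (2026).

\bibitem{BMV} M. Berti, A. Maspero and P. Ventura, Full description of Benjamin--Feir instability of Stokes waves in deep water, {\it Invent. Math.} 230 (2022), 651--711.

\bibitem{BM} T. J. Bridges and A. Mielke, A proof of the Benjamin--Feir instability, {\it Arch. Rational Mech. Anal.} 133 (1995), 145--198.

\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, {\it Comm. Math. Phys.} 34 (1973), 251--270.

\bibitem{CS} A. Constantin and W. Strauss, Exact steady periodic water waves with vorticity, {\it Comm. Pure Appl. Math.} 57 (2004), 481--527.

\bibitem{Cr1} A. D. D. Craik, The generation of Langmuir circulations by an instability mechanism, {\it J. Fluid Mech.} 81 (1977), 209--223.

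\bibitem{Cr2} A. D. D. Craik, Wave-induced longitudinal-vortex instability in shear flows, {\it J. Fluid Mech.} 125 (1982), 37--52.

\bibitem{CNS1} R. P. Creedon, H. Q. Nguyen and W. A. Strauss, Proof of the transverse instability of Stokes waves, {\it Ann. PDE} 11 (2025), no. 4.

\bibitem{CNS2} R. P. Creedon, H. Q. Nguyen and W. A. Strauss, Transverse instability of Stokes waves at finite depth, arXiv:2408.07169 (2024).

\bibitem{DJ} M.-L. Dubreil-Jacotin, Sur la d\'etermination rigoureuse des ondes permanentes p\'eriodiques d'ampleur finie, {\it J. Math. Pures Appl.} 13 (1934), 217--291.

\bibitem{FR} E. Frieman and M. Rotenberg, On hydromagnetic stability of stationary equilibria, {\it Rev. Modern Phys.} 32 (1960), 898--902.

\bibitem{Gal} B. Gallet, Surface gravity wave-mean flow interaction with comparable spatial scales. Part II: two-way coupling and wave-wave interactions, arXiv:2609.11631 (2026).

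\bibitem{Gar} C. Garrett, Generation of Langmuir circulations by surface waves: a feedback mechanism, {\it J. Marine Res.} 34 (1976), 117--130.

\bibitem{HN} F. Hamel and N. Nadirashvili, A Liouville theorem for the Euler equations in the plane, {\it Arch. Ration. Mech. Anal.} 233 (2019), 599--642.

\bibitem{HHY} T.-Y. Hsiao, V. M. Hur and Z. Yang, Unstable Stokes waves in constant vorticity flows of infinite depth, arXiv:2611.04528 (2026).

\bibitem{HL} V. M. Hur and Z. Lin, Unstable surface waves in running water, {\it Comm. Math. Phys.} 282 (2008), 733--796.

\bibitem{JRSY} Z. Jiao, L. M. Rodrigues, C. Sun and Z. Yang, Small-amplitude finite-depth Stokes waves are transversally unstable, arXiv:2409.01663 (2024).

\bibitem{Kato} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{Le} S. Leibovich, Convective instability of stably stratified water in the ocean, {\it J. Fluid Mech.} 82 (1977), 561--581.

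\bibitem{MMMSY} J. W. McLean, Y. C. Ma, D. U. Martin, P. G. Saffman and H. C. Yuen, Three-dimensional instability of finite-amplitude water waves, {\it Phys. Rev. Lett.} 46 (1981), 817--820.

\bibitem{NS} H. Q. Nguyen and W. A. Strauss, Proof of modulational instability of Stokes waves in deep water, {\it Comm. Pure Appl. Math.} 76 (2023), 1035--1084.

\bibitem{Ph} W. R. C. Phillips, On the spacing of Langmuir circulation in strong shear, {\it J. Fluid Mech.} 525 (2005), 215--236.

\bibitem{PW} W. R. C. Phillips and Z. Wu, On the instability of wave-catalysed longitudinal vortices in strong shear, {\it J. Fluid Mech.} 272 (1994), 235--254.

\bibitem{Si} B. Simon, The bound state of weakly coupled Schr\"odinger operators in one and two dimensions, {\it Ann. Physics} 97 (1976), 279--288.

\bibitem{VY} J. Vanneste and W. R. Young, A consistent phase-averaged model of the interactions between surface gravity waves and currents, arXiv:2602.21976 (2026).

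\end{thebibliography}

\end{document}
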